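\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{Coexistence in the Parabolic Standard Map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Lyapunov exponent, regarded as an integrable function on the torus, is continuous at Lewowicz's almost-hyperbolic map in the $C^4$ topology of area-preserving diffeomorphisms. Thus every map near this point of the Anosov boundary has a positive exponent on a set of nearly full area. For the parabolic standard map of Lerman and Meiss we also obtain elliptic islands, for a set of parameters that has positive measure in every neighborhood of zero. This proves the coexistence of positive and zero exponents that they proposed on numerical grounds.
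\end{abstract}

\section{Introduction}

Computed phase portraits of smooth area-preserving maps typically show elliptic islands scattered through a chaotic sea. KAM theory explains why the islands have positive area. It is much harder to show that the sea does, that is, that the exponent
\[
 \lambda_f(z)=\lim_{n\to\infty}\tfrac1n\log\|Df^n(z)\|
\]
is positive on a set of positive area $m$. By Pesin's formula $h_m(f)=\int\lambda_f\,dm$ \cite{Pes}, this is the same as positivity of the metric entropy. Smoothness must enter any proof, since a $C^1$-generic map that is not Anosov has zero exponent almost everywhere \cite{Boc}.

A natural place to look is just outside the set of Anosov maps. Lewowicz \cite{Lew} found a map with a degenerate saddle on the boundary of this set. Przytycki \cite{Prz} unfolded such a map so that an island appears while the exponent outside it stays positive. Liverani \cite{Liv}, and in great generality Berger and Turaev \cite{BT}, obtained positive entropy after a specially chosen small perturbation. These constructions rely on exactly coinciding separatrices, so they do not cover an open set of maps or a family given in advance.

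Recently OpenAI \cite{OAI} proved that Chirikov's standard map has positive entropy for all large parameters, and Slijep\v cevi\'c \cite{Sli} made the result effective. Both proofs depend on the large parameter, which makes a single step expand at nearly the maximal rate and reduces the study of tangencies to an explicit trigonometric relation. Neither feature is available near the Anosov boundary.

Following \cite{Ler,LM}, we consider on $\bT^2=\mathbb R^2/\bZ^2$ the maps
\begin{equation}\label{map}
 f_{\eps,\mu}(x,y)=(x+y+g(x),\,y+g(x)),\qquad
 g(x)=x+\tfrac1{2\pi}\left[\mu-(1+\eps)\sin2\pi x\right].
\end{equation}
Lewowicz's map is $f_0=f_{0,0}$. It is ergodic \cite{CE,LiM}, and we denote its exponent by $\lambda$. The parabolic standard map $f_\eps$, $\eps>0$, corresponds to
\[
 \mu=\mu_p(\eps)=\sqrt{\eps(2+\eps)}-\sec^{-1}(1+\eps).
\]
Lerman and Meiss \cite{LM} argued from computations that this family has both positive and zero exponents on sets of positive area. They also conjectured that it has elliptic orbits for arbitrarily small $\eps$. We prove the following.
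\begin{itemize}
\item As an area-preserving $f$ tends to $f_0$ in $C^4$, $\int|\lambda_f-\lambda|\,dm\to0$ (Th.~\ref{main}). So a whole neighborhood of $f_0$ has positive entropy. In particular, for \emph{every} small $\eps$, the exponent of $f_\eps$ is positive on a set whose area tends to one as $\eps\to0$.
\item Every interval $(0,\eps_1)$ contains a subinterval on which $f_\eps$ has an elliptic periodic orbit. For almost every $\eps$ in this subinterval, the exponent vanishes on a set of positive area (Th.~\ref{ell}).
\end{itemize}

The plan for the first result is taken from \cite{OAI}. One shows that near-total cancellations of growth are exponentially rare, by testing them at matched scales of past and future. One also shows that losses at the two ends of an expanding segment are almost independent. The idea of closing the argument with a superlinear inequality for the mean loss comes from \cite{Sli}. No estimate from those papers is used, and two ingredients are new. First, the obstruction to cancellation is an asymmetry of the degenerate saddle (\S\ref{dirs}). Second, we prove independence for first failure times of unrelated sizes (\S\ref{prod}), which lets a short counting argument replace the balance across scales in \cite{OAI,Sli}.

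\section{The Almost-Hyperbolic Map}\label{setup}

For $f_0$ the force $g$ is odd and strictly increasing, with derivative $V(x)=1-\cos2\pi x\ge0$. A lifted orbit has $y_j=x_j-x_{j-1}$, and a tangent vector along it has the form $(t_j,t_j-t_{j-1})$, where
\begin{align}
 x_{j+1}-2x_j+x_{j-1}&=g(x_j),\label{rec}\\
 t_{j+1}-2t_j+t_{j-1}&=V(x_j)t_j.\label{lin}
\end{align}
The map has the reversor $S(x,y)=(x-y,-y)$ and a degenerate saddle at $O=(0,0)$.

Let $\cC$ be the open cone of vectors with slope in $(0,1)$. Up to sign, such a vector has $0<t_{-1}<t_0$. Then $t_j$ is increasing and convex, and $(1+V(x_j))t_j\le t_{j+1}\le4t_j$. In particular $\lambda>0$. Convexity also gives
\begin{equation}\label{tail}
 \sum_{i\ge j}\frac1{t_it_{i+1}}
 \le\frac1{t_{j+1}-t_j}\sum_{i\ge j}\Big(\frac1{t_i}-\frac1{t_{i+1}}\Big)
 =\frac1{t_j(t_{j+1}-t_j)} .
\end{equation}
Hence $u_j=t_j\sum_{i\ge j}(t_it_{i+1})^{-1}$ is a bounded positive solution of \eqref{lin}. It is convex, and so nonincreasing. It spans an invariant line field $E^s$, which is continuous on all of $\bT^2$ by \eqref{tail}. The line $E^s$ never lies in $\cC$, and it lies in $S\cC$ when $x\notin\bZ$. Let $E^u$ be the image of this field under $S$. Almost everywhere, $E^s$ and $E^u$ are the Oseledets directions.

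In \S\ref{tang}--\S\ref{lyap}, $f$ is an area-preserving map in a fixed small $C^4$-neighborhood of $f_0$, on which $\log\|Df^{\pm1}\|\le L$. We write $z_j=f^j(z)$ and
\[
 G_j(z)=\log\|Df^j(z)\|,\qquad G(a,b)=G_{b-a}(z_a)=G_{a-b}(z_b),\qquad \eta=\lambda/30 .
\]
The letters $c$ and $C$ denote positive constants that may change from line to line.

\begin{lem}\label{tri}
If $\sigma_j=\log|Df^j(z)v|$ for some $v\ne0$, then for $a\le b$
\[
 e^{G(a,b)}\le C\sum_{j=a}^b e^{\sigma_a+\sigma_b-2\sigma_j}.
\]
\end{lem}
\begin{proof}
In orthonormal frames whose first vector is along $Df^jv$, each step is upper triangular. Its diagonal entries are $e^{\pm(\sigma_{j+1}-\sigma_j)}$, and its off-diagonal entry is bounded. Multiply these matrices.
\end{proof}

\section{Invariant Directions}\label{dirs}

We measure the slope of a vector $v$ relative to a transverse vector $t$ by
\[
 \Sigma(t,v)=\frac{\langle t,v\rangle}{|t|^2\,(t\wedge v)},
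\]
which depends only on the line through $v$. If $\det M=\pm1$, then writing $v=t^\perp/|t|^2+\Sigma\,t$ gives
\begin{equation}\label{beta}
 (\det M)\,\Sigma(Mt,Mv)=\Sigma(t,v)+\beta(M,t),\qquad
 \beta(M,t)=\frac{\langle Mt,Mt^\perp\rangle}{|Mt|^2|t|^2}.
\end{equation}
The next theorem says that no smooth change of slope can carry the stable directions along one curve to the unstable directions along another. Slopes along curves modulo smooth terms play a similar role in the templates of Tsujii and Zhang \cite{TZ}. The regularity of $E^s$ and $E^u$ for this map was studied in \cite{LiM}.

\begin{thm}\label{rough}
Let $\gamma_\pm:[0,1]\to\bT^2$ be $C^3$ curves with $\gamma_+'\in\cC$ and $\gamma_-'\in S\cC$. Then the function
\[
 \Psi=\Sigma(\gamma_-',E^u\circ\gamma_-)-\Sigma(\gamma_+',E^s\circ\gamma_+)
\]
is not $C^2$.
\end{thm}

For a curve $\gamma(\xi)$ with $\gamma'\in\cC$, let $t_j(\xi)$ be the solution of \eqref{lin} defined by $\gamma'(\xi)$, and put
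\[
 W_\gamma=\sum_{j\ge0}\frac1{t_jt_{j+1}},\qquad
 \Delta_hW(\xi)=W(\xi+h)+W(\xi-h)-2W(\xi).
\]

\begin{lem}\label{sing}
Let $\gamma$ be a $C^3$ curve with $\gamma'\in\cC$, and let $\xi_0$ be an interior parameter with $\gamma(\xi_0)\ne O$.
\begin{itemize}
\item[(a)] If $f_0^j\gamma(\xi_0)\to O$, then $\Delta_hW_\gamma(\xi_0)\ge h^{5/4+o(1)}$ as $h\to0^+$.
\item[(b)] Otherwise, $\Delta_hW_\gamma(\xi_0)\ge-Ch^{9/7}$ along some sequence $h\to0^+$.
\item[(c)] The parameters in case (a) are dense.
\end{itemize}
\end{lem}

The proof is in App.~\ref{saddle}. The positive sign in (a) arises because an orbit that is turned back by the saddle leaves sooner than one that passes over it with the opposite energy.

\begin{proof}[Proof of Th.~\ref{rough}]
Let $t=\gamma'$ and $u=(u_0,u_0-u_{-1})\in E^s$. Then $t\wedge u=-1$, and $u-W_\gamma t$ is vertical. Therefore
\[
 \Sigma(\gamma',E^s)=\Sigma(\gamma',(0,1))-W_\gamma .
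\]
Apply this to $\gamma_+$ and $S\gamma_-$, and use \eqref{beta} with $M=S$, whose determinant is $-1$. We find that $\Psi$ differs from the \emph{sum} $W_{\gamma_+}+W_{S\gamma_-}$ by a $C^2$ function.

Each curve meets $O$ at finitely many parameters. So we may choose $\xi_0$ in case (a) for $\gamma_+$ with $\gamma_-(\xi_0)\ne O$. Since $9/7>5/4$, in either case for $S\gamma_-$ we have $\Delta_h\Psi(\xi_0)\ge h^{5/4+o(1)}$ along a sequence $h\to0$. This is not $O(h^2)$.
\end{proof}

\section{Tangencies}\label{tang}

Let $\nu_{a,b}$ be the uniform probability measure on $z_a,\dots,z_{b-1}$. Let $\|\nu-m\|$ be the supremum of $\int\varphi\,d(\nu-m)$ over $1$-Lipschitz functions $\varphi$. Given $\delta>0$, define $T_n$ as the set of points $z$ for which, with some unit vector $v$,
\[
 \|\nu_{-n,0}-m\|\le\delta,\qquad\|\nu_{0,n}-m\|\le\delta,\qquad
 \max_\pm|Df^{\pm n}(z)v|\le e^{-(\lambda-\delta)n}.
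\]

\begin{thm}\label{rare}
There are $\delta,c,n_*>0$ such that $m(T_n)\le e^{-cn}$ for all $n\ge n_*$ and all $f$ in a $C^4$-neighborhood of $f_0$.
\end{thm}

We need three lemmas. Let $w$ be a unit vector at $z$, and let $w_j=Df^j(z)w$. Given $K$ and a closed subcone $\cC_0$ of $\cC$, call a time $j>0$ \emph{good} if $w_j\in\cC_0$ and
\begin{equation}\label{good}
 \big|\log|w_j|-\log|w_i|-\lambda(j-i)\big|\le\eta(j-i)+K,\qquad0\le i\le j .
\end{equation}
Good negative times are defined in the same way, using $f^{-1}$ and $S\cC_0$. For a vector $v$, call $j>0$ \emph{$\theta$-deviant} if $Df^jv$ makes an angle at least $\theta$ with $E^s(z_j)$. For $j<0$ use $E^u(z_j)$ instead.

\begin{lem}\label{stat}
Given $\kappa,\theta>0$, there are $K$ and $\cC_0$, depending only on $\kappa$, such that the following holds if $\delta$ is small, $n$ is large, and $f$ is close to $f_0$. Let $z\in T_n$, with vector $v$, and let $|w\wedge v|\ge1/2$. Then among the times $0<|j|\le n$, at most $\kappa n$ are not good and at most $\kappa n$ are $\theta$-deviant.
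\end{lem}
\begin{proof}
We treat positive times. Area preservation gives $|w_n|\ge\frac12e^{(\lambda-\delta)n}$. Take any sequence of such data with $\delta\to0$, $n\to\infty$ and $f\to f_0$. The empirical measures of $(z_j,w_j)$ on the projective bundle accumulate on $f_0$-invariant measures that project to $m$ and have mean growth rate at least $\lambda$. By Oseledets' theorem, the only such measure is the lift of $m$ to $E^u$. Likewise the empirical measures of $(z_j,Df^jv)$ converge to the lift of $m$ to $E^s$. Since $E^s$ is continuous and $E^u\subset\cC$ almost everywhere, this bounds the number of deviant times and, for a wide enough $\cC_0$, the number of times with $w_j\notin\cC_0$.

Choose $k$ so that $\int\big|\frac1k\log\|Df_0^k|_{E^u}\|-\lambda\big|\,dm<\kappa\eta/4$. Far along the sequence, the numbers $a_i=\big|\frac1k\log(|w_{i+k}|/|w_i|)-\lambda\big|$, $0\le i<n$, then have mean less than $\kappa\eta/4$. By the maximal inequality, all but $\kappa n/4$ times $j$ satisfy $\sum_{l=i}^{j-1}a_l\le\eta(j-i)$ for every $0\le i<j$. At these times \eqref{good} holds with $K=2Lk$.
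\end{proof}

\begin{lem}\label{dist}
Given $K$ and $\cC_0$, there is $\rho>0$ with the following property. Let $I$ be a segment through $z$ in the direction $w$, and let $j>0$ be a good time with
\begin{equation}\label{match}
 e^{-L}\rho\le|I|\,|w_j|\le\rho .
\end{equation}
Parameterize $I$ affinely by $\gamma_0:[0,1]\to I$, and put $\gamma_i=f^i\circ\gamma_0$. Then $\|\gamma_j\|_{C^4}\le C$, the vector $\gamma_j'$ stays in a fixed compact subset of $\cC$, and $|\gamma_j'|$ varies by at most a factor of two. Moreover, for every $v$ transverse to $I$,
\[
 \Sigma(\gamma_j',Df^jv)=\Sigma(\gamma_0',v)+b_j,
\]
where $b_j$ is a function on $[0,1]$, independent of $v$, with $|b_j'''|\le C$. The same holds for $j<0$, with $S\cC$ in place of $\cC$.
\end{lem}

The proof is in App.~\ref{curves}.

\begin{lem}\label{gap}
There is an integer $p$ with the following property. Suppose that $\gamma_\pm$ satisfy the bounds of Lemma~\ref{dist} for positive and negative times, respectively, and that $|b'''|\le2C$. Then $|\Psi-b|\ge1/p$ on some dyadic subinterval of $[0,1]$ of length $2^{-p}$.
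\end{lem}
\begin{proof}
Otherwise take a counterexample for each $p$. The functions $\Psi$ are uniformly bounded, so $b$ is bounded at three well-separated points, and hence in $C^3$. Along a subsequence, $\gamma_\pm$ converge in $C^3$, $b$ converges in $C^2$, and $\Psi$ converges uniformly. In the limit $\Psi=b$, which contradicts Th.~\ref{rough}.
\end{proof}

The rest of the proof is a mean porosity argument, in the spirit of \cite{KR}.

\begin{proof}[Proof of Th.~\ref{rare}]
Every unit vector $v$ has $|w\wedge v|\ge1/2$ for one of the two coordinate vectors $w$. By Fubini's theorem, it is enough to fix $w$ and a circle in the direction $w$, and to bound the length of the set $T$ of points of $T_n$ on this circle whose vector has $|w\wedge v|\ge1/2$.

Fix $K$ and $\cC_0$ from Lemma~\ref{stat} with $\kappa=\lambda/(4L+2)$. Then fix $\rho$ and $p$. Call a dyadic interval $I$ of the circle \emph{active} if some point of $I$ has good times $-n\le j_-<0<j_+\le n$ that both satisfy \eqref{match}. Make one such choice for each active $I$. Lemma~\ref{gap}, applied with $\gamma_\pm=\gamma_{j_\pm}$ and $b=b_{j_-}-b_{j_+}$, gives a dyadic subinterval of $I$ of length $2^{-p}|I|$. We call it the \emph{gap} of $I$.

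A point of $T$ lies in at least $\lambda n/2$ active intervals. Indeed, for each level $q$ take the first time, in each direction, at which $2^{-q}|w_j|\ge e^{-L}\rho$. For small $\delta$ and large $n$, at least $\lambda n$ levels give times with $0<|j_\pm|\le n$, and these satisfy \eqref{match} with $|I|=2^{-q}$. Each time serves at most $2L+1$ levels, so at most $\lambda n/2$ levels use a time that is not good.

On the other hand, a point of $T$ lies in few gaps. By Lemma~\ref{dist}, its vector $v$ satisfies
\[
 \Sigma(\gamma_-',Df^{j_-}v)-\Sigma(\gamma_+',Df^{j_+}v)=b .
\]
In the gap $|\Psi-b|\ge1/p$, so $j_+$ or $j_-$ is $\theta$-deviant for a fixed $\theta>0$. At this point $|I||w_{j_\pm}|$ still lies between two fixed positive constants, so each time accounts for boundedly many levels. Apply Lemma~\ref{stat} again, with a number $\kappa'$ that may be as small as we please. The point then lies in at most $C\kappa'n$ gaps.

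For each residue class of levels modulo $p$, form a product $\Pi$ over the active intervals $I$ with level in that class. The factor belonging to $I$ is $1/2$ on its gap, $1+\frac1{2(2^p-1)}$ on the rest of $I$, and $1$ outside $I$. It has mean one on $I$, and it is constant on dyadic intervals $p$ levels finer. Hence $\int\Pi=1$.

At a point of $T$, some class has at least $\lambda n/(2p)$ nontrivial factors, of which at most $C\kappa'n$ equal $1/2$. If $\kappa'$ is small, that product is at least $e^{2cn}$ for a fixed $c>0$. Thus $T$ has length at most $pe^{-2cn}$.
\end{proof}

\section{Past and Future}\label{prod}

Let $\mathbf e_j(z)$ be the direction most contracted by $Df^j(z)$. By Oseledets' theorem we can fix $K_1$ and a closed subcone $\cC_1$ of $\cC$ so that the set
\[
 R=\big\{z:\ \big|G_j(z)-\lambda|j|\big|<\eta|j|+K_1\text{ for }|j|\le n_1,\ \
 \mathbf e_{-n_1}\in\operatorname{int}\cC_1,\ \ \mathbf e_{n_1}\in\operatorname{int}S\cC_1\big\}
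\]
has area greater than $3/4$ when $f=f_0$ and $n_1$ is large. The sets on which the expected growth fails at some later time are
\[
 F^\pm_M(\delta_1)=\{z:\ |G_{\pm j}(z)-\lambda j|>\delta_1j\text{ for some }n_1\le j\le M\}.
\]

\begin{thm}\label{indep}
Fix $0<\delta_1\le\eta$. There is a constant $C$ such that, for all large $n_1$ and all $M,M'$,
\[
 m\big(R\cap F^+_M(\delta_1)\cap F^-_{M'}(\delta_1)\big)
 \le C\,m\big(F^+_M(\delta_1/2)\big)\,m\big(F^-_{M'}(\delta_1/2)\big).
\]
\end{thm}

Suppose that $a$ is large and that
\begin{equation}\label{reg}
 |G_j(z)-\lambda j|\le\eta j+K_2,\qquad0\le j\le a .
\end{equation}
Define a \emph{tube} around $z$ and its \emph{width} by
\[
 U(z,\rho)=\{z':\ |f^jz'-f^jz|\le\rho e^{-\lambda j/2},\ 0\le j\le a\},\qquad
 r(z)=\min_{0\le j\le a}e^{-\lambda j/2-G_j(z)}.
\]

\begin{lem}\label{tube}
Given $K_2$ and $c_0>0$, the following hold for a small fixed $\rho$, with constants independent of $z$, $a$ and $f$.
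\begin{itemize}
\item[(a)] For $j\le a$, the angle between $\mathbf e_j(z)$ and $\mathbf e_a(z)$ is at most $Ce^{-\lambda j}$.
\item[(b)] For $j\le a$ and $z'\in U(z,2\rho)$, $|G_j(z')-G_j(z)|\le\log2$.
\item[(c)] If two points of $U(z,2\rho)$ differ by a vector that makes an angle at least $c_0$ with $\mathbf e_a(z)$, then they are within $Cr(z)$ of each other.
\item[(d)] $m(U(z,\rho))\ge c\,r(z)$.
\end{itemize}
\end{lem}

The proof is in App.~\ref{tubes}.

\begin{proof}[Proof of Th.~\ref{indep}]
Let $Z$ be the set on the left. For $z\in Z$, let $a(z)\ge n_1$ be the \emph{first} time that puts $z$ in $F_M^+(\delta_1)$. Then \eqref{reg} holds up to $a(z)$ with $K_2=K_1+L+\lambda$. By Lemma~\ref{tube}(b), $U(z,\rho)\subset F_M^+(\delta_1/2)$.

Select a maximal family of disjoint tubes $U(z^i,\rho)$, $z^i\in Z$, taking smaller values of $a$ first. The tube of any $z\in Z$ meets a selected tube with $a(z^i)\le a(z)$, so $z\in U(z^i,2\rho)$. By (d),
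\[
 \sum_ir(z^i)\le C\,m(F_M^+(\delta_1/2)).
\]
The same construction for $f^{-1}$ covers $Z$ by backward tubes of radius $2\rho$. Their widths $r'_k$ satisfy $\sum_kr'_k\le C\,m(F_{M'}^-(\delta_1/2))$.

By (a) and the definition of $R$, the contracted directions of a forward tube and a backward tube make an angle at least $2c_0$, for a fixed $c_0>0$. So (c) applies, in one tube or the other, to any two points of their intersection. The intersection therefore has diameter at most $C\max(r(z^i),r_k')$. Again by (c), it meets each line perpendicular to the contracted direction of the thinner tube in a set of length at most $C\min(r(z^i),r'_k)$. Its area is thus at most $Cr(z^i)r_k'$. Now sum over $i$ and $k$.
\end{proof}

\section{Lyapunov Exponents}\label{lyap}

\begin{thm}\label{main}
As the area-preserving diffeomorphism $f$ tends to $f_0$ in the $C^4$ topology,
\[
 \int_{\bT^2}|\lambda_f-\lambda|\,dm\to0 .
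\]
In particular $h_m(f)\to\lambda>0$ and $m\{\lambda_f>\lambda/2\}\to1$.
\end{thm}

The proof follows one tangent vector and charges each loss of growth either to a tangency or to a failure in both past and future. The excursions used below are related to the neutral blocks of \cite{BCS}.

\begin{proof}
\emph{Choice of scales.} Take $\delta$ from Th.~\ref{rare}. Let $\delta_1\le\eta$ be a small multiple of $\delta$, the multiple depending only on $\lambda$ and $L$. Let $\omega>0$ be arbitrarily small. The constants below do not depend on $\omega$.

Choose integers $n_0<n_1<\dots<n_5$ in turn, with $n_{i-1}+\log n_i\le\omega^2n_i$. Put
\[
 \chi(z)=\big|G_{n_0}(z)/n_0-\lambda\big|+\|\nu_{0,n_0}-m\|,\qquad
 d_N=\lambda-\frac1N\int G_N\,dm .
\]
Let $B$ be the set of points for which fewer than half of $z_0,\dots,z_{n_2-1}$ lie in $R$. We take $n_1\ge n_*$ large enough for \S\ref{prod}. By ergodicity we can also arrange that, for $f=f_0$,
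\begin{equation}\label{start}
 \int\chi\,dm<\omega,\qquad\sum_{n\ge n_1}ne^{-cn}<\omega,\qquad m(B)<\omega,\qquad d_{n_4},\,d_{n_5}<\omega ,
\end{equation}
with $c$ from Th.~\ref{rare}. These inequalities concern finitely many iterates, and $R$ is defined by open conditions. So they persist for $f$ near $f_0$. Fix such an $f$, to which Th.~\ref{rare} also applies.

Cutting $[a,b]$ into blocks of length $n_0$ and averaging over the position of the cuts gives
\begin{equation}\label{upper}
 \max\big\{G(a,b)-\lambda(b-a),\ (b-a)\|\nu_{a,b}-m\|\big\}\le\sum_{a\le j<b}\chi(z_j)+Cn_0 .
\end{equation}

\emph{Double failures.} Let $N\ge n_5$ and $\bar d=d_N+4\omega$. The function
\[
 D(a,b)=\sum_{a\le j<b}(\lambda+2\chi(z_j))-G(a,b)
\]
is superadditive. By \eqref{upper} it is at least $-Cn_0$, so in particular $\bar d>0$. Also by \eqref{upper}, if $j\ge n_1$ and $|G(t,t+j)-\lambda j|>\delta_1j/2$, then $D(t,t+j)>\delta_1j/4$.

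For $M<N$, cover the times $t\in[0,N-M]$ with $z_t\in F_M^+(\delta_1/2)$ greedily by disjoint intervals $[t,t+j)$ of this kind. There are at most $N/n_1$ of them. By superadditivity, their total length is at most $(4/\delta_1)(D(0,N)+2\omega N)$. Integrating, and arguing symmetrically for the past, we obtain
\[
 m\big(F_M^\pm(\delta_1/2)\big)\le C\bar d\,\frac N{N-M}.
\]
Let $Z_t=R\cap F^+_{N-t}(\delta_1)\cap F_t^-(\delta_1)$, which is empty for $t=0$ and $t=N$. By Th.~\ref{indep} and the inequality $\min(1,x)\le x^{3/4}$,
\[
 \sum_{t=0}^Nm(Z_t)\le C\bar d^{\,3/2}\sum_{0<t<N}\Big(\frac Nt\cdot\frac N{N-t}\Big)^{3/4}\le C\bar d^{\,3/2}N .
\]
Define the weights
\[
 \psi_t=\Big(\chi+\mathbf 1_B+\mathbf 1_{Z_t}+\sum_{n\ge n_1}n\mathbf 1_{T_n}\Big)(z_t).
\]
With Th.~\ref{rare} and \eqref{start}, we have shown that
\begin{equation}\label{weights}
 \int\sum_{t=0}^N\psi_t\,dm\le C(\omega+\bar d^{\,3/2})N .
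\end{equation}

\emph{Excursions.} Fix $z$. The fraction of unit vectors $v$ with $|Df^j(z)v|\le\kappa$ is at most $\kappa$. So we can choose $v$ such that $\sigma_j=\log|Df^j(z)v|\ge-2\log(j+2)$ for all $j\ge0$.

For each $b\in[0,N]$, let $a\ge0$ be the least index such that $\sigma_j\ge\sigma_b$ on $[a,b]$. Call $I=[a,b]$ an \emph{excursion} if $|I|=b-a\ge n_3$. Any two excursions are nested or disjoint. Moreover $\sigma_a-\sigma_b\le C\log|I|$, by minimality if $a>0$ and by the choice of $v$ if $a=0$. We claim that every excursion satisfies
\begin{equation}\label{charge}
 |I|\le C\sum_{t\in I}\psi_t .
\end{equation}

We may assume that $\sum_{t\in I}\chi(z_t)\le\delta_1|I|$. Then \eqref{upper} gives
\begin{equation}\label{speed}
 |\sigma_j-\sigma_i|\le\lambda|j-i|+2\delta_1|I|,\qquad i,j\in I .
\end{equation}
Let $u$ be the last time in $I$ with $G(a,u)\ge(\lambda-\delta_1)(u-a)$. Let $u'$ be the first time in $I$ with $G(u',b)\ge(\lambda-\delta_1)(b-u')$.

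Suppose first that $u'-u\ge\delta_1|I|$. Every $t$ in $J=(u+n_1,u'-n_1)$ fails in both directions, so $z_t\in Z_t$ whenever $z_t\in R$. Counting visits to $R$ in the windows of length $n_2$ contained in $J$ gives
\[
 2\sum_{t\in J}\mathbf 1_R(z_t)+\sum_{t\in J}\mathbf 1_B(z_t)\ge\delta_1|I|-Cn_2\ge\tfrac12\delta_1|I| .
\]
This proves \eqref{charge} in the first case.

Suppose instead that $u'-u<\delta_1|I|$. Subtract a constant so that $\sigma_b=0$; then $\sigma\ge0$ on $I$. Lemma~\ref{tri} on $[a,u]$ and on $[u',b]$ gives
\[
 \sigma_u\ge\lambda(u-a)-2\delta_1|I|,\qquad\sigma_{u'}\ge\lambda(b-u')-2\delta_1|I| .
\]
Put $n=\lfloor|I|/2\rfloor$ and $t=a+n$. Comparison with \eqref{speed} shows that $u\le t+C\delta_1|I|$ and $u'\ge t-C\delta_1|I|$. Hence $|u-t|\le C\delta_1|I|$, and therefore
\[
 \sigma_t-\sigma_{t\pm n}\ge(\lambda-C\delta_1)n .
\]
By \eqref{upper}, both $\nu_{t-n,t}$ and $\nu_{t,t+n}$ are within $C\delta_1$ of $m$. In this case the constants depend only on $\lambda$ and $L$, so the choice of $\delta_1$ gives $z_t\in T_n$. Then $\psi_t\ge n$, and \eqref{charge} follows.

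Summing over maximal excursions, we conclude that their union $\mathcal E$ contains at most $C\sum_{t=0}^N\psi_t$ times.

\emph{Growth outside the excursions.} Let $0\le t\le N-n_4$, and let $b$ minimize $\sigma$ on $[t,t+n_4]$. If $t\notin\mathcal E$, then $b-t<n_3$, so $\sigma_b\ge\sigma_t-Ln_3$. Lemma~\ref{tri} then gives
\[
 \sigma_{t+n_4}-\sigma_t\ge G(t,t+n_4)-\omega n_4 .
\]
For $t\in\mathcal E$, the same holds with $2L$ in place of $\omega$. The sum over $t$ of the left sides is at most $n_4G(0,N)+Ln_4^2$. Thus
\[
 G(0,N)\ge\frac1{n_4}\sum_{t=0}^{N-n_4}G(t,t+n_4)-\omega N-Ln_4-C\sum_{t=0}^N\psi_t .
\]
Integrating and using \eqref{start} and \eqref{weights}, we find a constant $C_*\ge5$ such that
\begin{equation}\label{boot}
 d_N+4\omega\le C_*\omega+C_*(d_N+4\omega)^{3/2}\qquad\text{for all }N\ge n_5 .
\end{equation}

Now $d_{n_5}+4\omega\le5\omega$, and $|d_{N+1}-d_N|\le2L/N\le\omega$. If $\omega$ is so small that $(3C_*\omega)^{3/2}\le\omega$, induction with \eqref{boot} gives $d_N+4\omega\le2C_*\omega$ for all $N\ge n_5$. Hence $\int\lambda_f\,dm\ge\lambda-2C_*\omega$.

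Finally, \eqref{upper} and Birkhoff's theorem give $\int(\lambda_f-\lambda)_+\,dm\le\omega$. Therefore $\int|\lambda_f-\lambda|\,dm\le(2C_*+2)\omega$.
\end{proof}

\section{Elliptic Dynamics}

We return to the family $f_\eps$, and $g$ is now given by \eqref{map} with $\mu=\mu_p(\eps)$. Let $x_p=\frac1{2\pi}\sec^{-1}(1+\eps)$. Then $g(x_p+u)=c_2u^2+O(u^3)$ with $c_2>0$. Moreover, $g>0$ on $[-x_p,\infty)\setminus\{x_p\}$, $g\ge1$ on $[1-x_p,\infty)$, and $g'\ge0$ on $[x_p,1-x_p]$.

\begin{thm}\label{ell}
Every interval $(0,\eps_1)$ contains a subinterval on which $f_\eps$ has an elliptic periodic orbit. For almost every $\eps$ in this subinterval, $\lambda_{f_\eps}=0$ on a set of positive area.
\end{thm}

\begin{lem}\label{trace}
For each $\eps>0$, the map $f_\eps$ has a point $z$, fixed by some iterate $f_\eps^q$, with $\operatorname{tr}Df_\eps^q(z)<2$.
\end{lem}
\begin{proof}
Solve \eqref{rec} with $x_{-1}=x_0=x_p-\zeta$, where $0<\zeta<x_p$. For $j\ge1$ the increments $y_j$ are positive and tend to infinity. For $\zeta=0$ they vanish. By the intermediate value theorem, there are arbitrarily small $\zeta>0$ for which some $n$ satisfies
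\[
 x_{n+1}-x_{n-1}=y_n+y_{n+1}=1 .
\]
Modulo one, this sequence is symmetric about $j=-1/2$ and about $j=n$, so it has period $q=2n+1$. Since $g(x_n)=1-2y_n<1$, we have $x_n<1-x_p$.

Let $t_j$ and $s_j$ be the linearized solutions with $t_{-1}=t_0=1$ and $-s_{-1}=s_0=1$. The monodromy is the product of the two reflections of the solution space. The first fixes $t$ and reverses $s$. Expanding $t$ and $s$ in solutions that are even and odd about $n$ gives
\[
 \operatorname{tr}Df_\eps^q=2+s_n(t_{n+1}-t_{n-1}).
\]

Put $\tau=j\sqrt{c_2\zeta}$. As $\zeta\to0$, the sequence $(x_j-x_p)/\zeta$ converges, with its difference quotients, to the solution of
\[
 \ddot X=X^2,\qquad X(0)=-1,\qquad\dot X(0)=0 .
\]
Likewise $-t_j$ converges to $X+\tau\dot X/2$, and a positive multiple of $s_j$ converges to $\dot X$. Once $X>0$, both limits are positive with positive derivative. So for small $\zeta$ there is $j_1<n$, with $x_{j_1}>x_p$, at which $-t$ and $s$ are positive and increasing. Since $g'(x_j)\ge0$ for $j_1\le j\le n$, they remain so up to time $n+1$. Hence the trace is less than $2$.
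\end{proof}

We use Herman's last geometric theorem, in the form proved by Fayad and Krikorian \cite{FK}. It states that an elliptic fixed point of a smooth area-preserving map, with Diophantine rotation number, is accumulated by a positive area of smooth invariant circles, on each of which the map is smoothly conjugate to a rotation. No twist condition is required. The continuation argument below is of the type used by Yorke and Alligood \cite{YA}.

\begin{proof}[Proof of Th.~\ref{ell}]
Take the orbit of Lemma~\ref{trace} at $\eps_1$. By the implicit function theorem it continues analytically as $\eps$ decreases, over a maximal interval $(\eps_*,\eps_1]$, $\eps_*\ge0$, on which its trace is less than $2$. Along a sequence $\eps\to\eps_*$ it converges to a periodic orbit of $f_{\eps_*}$.

The limiting trace equals $2$. If $\eps_*>0$, a smaller trace would allow further continuation. If $\eps_*=0$, every periodic orbit has trace at least $2$, because the positive solution $u_j$ of \S\ref{setup} gives a positive multiplier.

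So the trace is a nonconstant analytic function that takes values in $(-2,2)$. On some subinterval the orbit is elliptic, and its rotation number has nonzero derivative. This rotation number is then Diophantine for almost every $\eps$ in the subinterval. On the resulting invariant circles the tangential exponent is zero, and by area preservation so is the other one.
\end{proof}

\section{Conclusions}

Theorems \ref{main} and \ref{ell} establish the mixed dynamics proposed in \cite{LM}, in the family for which it was proposed.
\begin{itemize}
\item Positive entropy holds on a $C^4$-neighborhood of a non-Anosov map, with no exceptional parameters and no further perturbation. The entropy is continuous at $f_0$.
\item Elliptic orbits of $f_\eps$ occur for arbitrarily small $\eps$.
\item For a set of parameters with positive measure in every interval $(0,\eps_1)$, both $\{\lambda_{f_\eps}>0\}$ and $\{\lambda_{f_\eps}=0\}$ have positive area. The area of the second set tends to zero with $\eps$.
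\end{itemize}
The neighborhood is found by compactness and is not explicit. We have not shown that the sea is ergodic, or that islands occur for generic $\eps$. The proof makes no use of the channel constructed in \cite{LM}, and it does not decide their conjectures about the area of that channel and the dynamics outside it.

\section*{Appendices}
\appendix

\section{The Degenerate Saddle}\label{saddle}

Here we prove Lemma~\ref{sing}, so $g$ is the force of $f_0$. Let $x_j(\xi)$ be the lifted orbit of $\gamma(\xi)$, and let $t_j=x_j'$. Take $\xi_0=0$ and, reversing $\xi$ if necessary, $0<t_{-1}<t_0$. Constants may depend on $\gamma$. Subtracting an integer solution of $m_{j+1}-3m_j+m_{j-1}=0$ from a solution of \eqref{rec} gives another lift of the same orbit.

\subsection*{Proof of (c)}
By \eqref{rec}, the second difference of $|x_j|$ is at least $|g(x_j)|$. So a bounded forward solution has $\sum|g(x_j)|<\infty$, and it tends to zero.

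Since $x_{j+1}-3x_j+x_{j-1}$ is bounded, $x_j(\xi)=\Theta(\xi)\phi^{2j}+O(1)$, where $\phi$ is the golden mean and $\Theta$ is continuous. The function $\Theta$ is strictly increasing because $t_j\to\infty$. The corresponding coefficients of the integer solutions $m_j$ form a nontrivial group that is invariant under multiplication by $\phi^{-2}$, and so is dense. When $\Theta(\xi)$ lies in this group, some $x_j-m_j$ is bounded, and the orbit tends to $O$.

\subsection*{Derivatives}
Let $\ell_j=t_j'/t_j$. Differentiating \eqref{lin} gives
\[
 t_jt_{j+1}(\ell_{j+1}-\ell_j)=Q_j,\qquad Q_j=Q_{-1}+\sum_{i=0}^jV'(x_i)t_i^3,
\]
where $Q_{-1}$ is $C^1$. Suppose that at some $\xi$, with $p=0$ or $p=1$,
\begin{equation}\label{hyp}
 \sum_{i=0}^j|V'(x_i)|t_i^3\le C(j+1)^pt_j^3\qquad\text{for all }j\le n .
\end{equation}
Since $t_j$ increases, we obtain in turn, for $j\le n$,
\begin{gather}
 |\ell_{j+1}-\ell_j|\le C(j+1)^pt_j,\qquad|\ell_{j+1}|\le C(j+1)^{p+1}t_j,\label{first}\\
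 |Q_j'|\le C(j+1)^{2p+1}t_j^4,\qquad|\ell_{j+1}'|\le C(j+1)^{2p+2}t_j^2 .\notag
\end{gather}
The last bound uses $\ell_{j+1}'-\ell_j'=Q_j'/(t_jt_{j+1})-(\ell_{j+1}+\ell_j)(\ell_{j+1}-\ell_j)$. Therefore
\begin{equation}\label{second}
 \Big|\Big(\frac1{t_jt_{j+1}}\Big)''\Big|
 =\frac{|(\ell_j+\ell_{j+1})^2-\ell_j'-\ell_{j+1}'|}{t_jt_{j+1}}\le C(j+1)^{2p+2}.
\end{equation}
Note that \eqref{hyp} always holds with $p=1$.

\subsection*{Passages}
With $\alpha=\sqrt3/\pi$ we have $g(x)=2x^3/\alpha^2+O(x^5)$. Given $0<\alpha_1<\alpha<\alpha_2$, there is $r_0>0$ such that every solution with $x_0>0$ and $|x_j|\le4r_0$ for $0\le j\le k$ satisfies
\begin{equation}\label{pass}
 \frac{\alpha_1}{j+\alpha_1/x_0}-\frac Ck\le x_j,\qquad|x_j|\le\frac{\alpha_2}j+\frac Ck,\qquad0<j\le k/2 .
\end{equation}
Indeed, \eqref{rec} obeys the comparison principle because $g$ is increasing. For $j_0=\alpha_2/(4r_0)$ large, $\alpha_2/(j+j_0)+\alpha_2/(k-j+j_0)$ is a supersolution that dominates $\pm x_j$ at both ends. This gives the upper bound. The proposed lower bound is a subsolution. For large $C$ it lies below $x_j$ at $j=0$ and, by the upper bound, at $j=\lfloor k/2\rfloor$.

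Letting $k\to\infty$ shows that a nonzero solution tending to zero satisfies $x_j\sim\pm\alpha/j$. Along it, $V(x_j)\sim6/j^2$.

On a block $J\le j\le\Lambda J$, with $\Lambda$ fixed and $J$ large, equation \eqref{lin} with potential $(6+o(1))/j^2$ is a convergent discretization of $\ddot Y=6Y/s^2$, where $s=j/J$. The solutions of this equation are $as^3+bs^{-2}$. We use this in two ways.

First, $Y(1),\dot Y(1)\ge0$ implies $|b|\le3a/2$, so $s\dot Y/Y=3+O(\Lambda^{-5})$ at $s=\Lambda$. Since $\Lambda$ is arbitrary, along a nonzero solution tending to zero we have
\begin{equation}\label{three}
 j\,(t_{j+1}/t_j-1)\to3 .
\end{equation}

Second, consider a passage with $|x_j|\le4r_0$ on $[0,k]$ and $|x_0|,|x_k|\ge r_0$. Given $\kappa>0$, take $\alpha_1$ near $\alpha$. Then \eqref{pass} shows that both $V(x_j)$ and $V(x_{k-j})$ are at least $(6-\kappa)/j^2$ for $C\le j\le k/C$. The growth of $t$ over a block is monotone in the potential and in the initial slope. With zero initial slope, $Y$ grows by a factor at least $\frac25\Lambda^3$ from $s=1$ to $s=\Lambda$, and by at least $\frac35\Lambda^2$ in the opposite direction. So for small $\kappa$, an incoming block and its outgoing mirror image together give a factor at least $\Lambda^5/6$. Fix $\Lambda$ with $\Lambda^5/6\ge\Lambda^{4.6}$, and then fix $\kappa$ and $r_0$. Multiplying over the blocks gives
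\begin{equation}\label{five}
 t_k\ge c\,k^{4.6}\,t_0 .
\end{equation}

\subsection*{Proof of (b)}
Call $j$ a \emph{return} if $x_j(0)$ is farther than $r_0$ from $\bZ$. Between returns, the nearest integers solve the recurrence for $m_j$. So a long interval between consecutive returns is, in a suitable lift, a passage as in \eqref{five}. There are infinitely many returns, since otherwise some lift is bounded and the orbit tends to $O$.

At a return, $t_{j+1}\ge(1+c)t_j$. Hence at most $C\log t_j$ returns precede a large return $j$, and by \eqref{five} consecutive ones are at most $Ct_j^{1/4.6}$ apart. Thus $t_j\ge j^{9/2}$ at all large returns.

Split $W_\gamma$ at such a return. Apply \eqref{second} with $p=1$ to the first $j$ terms. The remaining terms are positive at $\xi=\pm h$, and at $\xi=0$ their sum is at most $Ct_j^{-2}$ by \eqref{tail}. Therefore
\[
 \Delta_hW_\gamma(0)\ge-Ch^2j^5-Ct_j^{-2}.
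\]
For $h=t_j^{-14/9}$, the right side is at least $-Ct_j^{-2}=-Ch^{9/7}$.

\subsection*{Proof of (a)}
Using the symmetry $(x,\xi)\mapsto(-x,-\xi)$, we may take $x_j(0)\sim\alpha/j$. Put $\tau_j=t_j(0)$. By \eqref{three},
\[
 \tau_k=k^{3+o(1)},\qquad\tau_{\lfloor ks\rfloor}/\tau_k\to s^3,\qquad
 \tau_i/\tau_j\le C(i/j)^2\quad(1\le i\le j).
\]
As $h\to0$, choose $k=k(h)$ so that $hk\tau_k\to\alpha$.

There is $s_0>0$ such that $\frac12\le t_j(\xi)/\tau_j\le2$ for $j\le s_0k$ and $|\xi|\le h$. To see this, use induction on $j$. As long as the bounds hold, $|x_j(\xi)|\le C/(j+1)$, because $hj\tau_j\le C(j/k)^3$. Then $|V'(x_j)|\le C/(j+1)$, and \eqref{hyp} holds with $p=0$. Now \eqref{first} gives
\begin{equation}\label{close}
 |\log(t_{j+1}(\xi)/\tau_{j+1})|\le Ch(j+1)\tau_j ,
\end{equation}
which continues the induction if $s_0$ is small.

For $\iota=\pm1$, regard $kx_j(\iota h)/\alpha$ and $t_j(\iota h)/\tau_k$ as functions of $s=j/k$. On compact subsets of $(0,s_0]$ they are bounded, and so are their second difference quotients. Any limit $(X,Y)$ solves
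\[
 \ddot X=2X^3,\qquad\ddot Y=6X^2Y .
\]
By \eqref{close}, it has $Y=s^3+O(s^7)$ and $X=1/s+\iota s^3+O(s^7)$ as $s\to0$. These conditions determine the limit. Namely, $X$ is the solution with a pole at zero and $\dot X^2=X^4-10\iota$, and
\[
 Y=\frac{X+s\dot X}{4\iota}.
\]
The convergence extends to compact subsets of $(0,s_\iota)$, where $s_\iota$ is the next pole of $X$. In terms of Euler's beta function,
\begin{align*}
 s_{1}&=\frac2{10^{1/4}}\int_1^\infty\frac{dX}{\sqrt{X^4-1}}=\frac{\mathrm B(\frac14,\frac12)}{2\cdot10^{1/4}},\\
 s_{-1}&=\frac2{10^{1/4}}\int_0^\infty\frac{dX}{\sqrt{X^4+1}}=\frac{\mathrm B(\frac14,\frac14)}{2\cdot10^{1/4}} .
\end{align*}
In particular $s_1<s_{-1}$.

The Wronskian $\ddot XY-\dot X\dot Y$ equals $5$, so $(\dot X/Y)^{\textstyle\cdot}=5/Y^2$. As $s\to s_\iota$, we have $\dot X/Y\to4\iota/s_\iota$. Near zero, $sX$ is a power series in $\iota s^4$. Hence, for a constant $A$ independent of $\iota$,
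\[
 5\int_\kappa^{s_\iota}\frac{ds}{Y^2}=\frac{4\iota}{s_\iota}+\kappa^{-5}+\frac{A\iota}\kappa+O(\kappa^3).
\]

Now split $(\tau_k^2/k)\,\Delta_hW_\gamma(0)$ at $j=\kappa k$. By \eqref{second} with $p=0$, the terms with $j\le\kappa k$ contribute $O(\kappa^3)$. At $\xi=0$, the sum of the other terms tends to $\int_\kappa^\infty s^{-6}ds=\kappa^{-5}/5$, by \eqref{tail} and \eqref{three}. At $\xi=\pm h$ these terms are positive, so Fatou's lemma applies. The divergent terms cancel, and letting $\kappa\to0$ gives
\[
 \liminf_{h\to0}\frac{\tau_k^2}k\,\Delta_hW_\gamma(0)\ge\frac45\Big(\frac1{s_1}-\frac1{s_{-1}}\Big)>0 .
\]
Since $k/\tau_k^2=k^{-5+o(1)}$ and $h=k^{-4+o(1)}$, this proves (a).

\section{Distortion of Curves}\label{curves}

Here we prove Lemma~\ref{dist}. First use an affine parameter $\xi$ on $I$ with $\gamma_0(0)=z$ and $|\gamma_j'(0)|=1$, so that $|\xi|\le\rho$. Suppose that at some $\xi$,
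\begin{equation}\label{ansatz}
 \big|\log|\gamma_i'|+\lambda(j-i)\big|\le\eta(j-i)+K+1,\qquad0\le i\le j .
\end{equation}
Lemma~\ref{tri} gives $\|Df^{i-l}(\gamma_l)\|\le Ce^{\lambda(i-l)+4\eta(j-l)}$ for $l\le i\le j$. We claim that
\begin{equation}\label{ders}
 |\gamma_i^{(k)}|\le Ce^{-(k\lambda-(5k-4)\eta)(j-i)},\qquad1\le k\le4 .
\end{equation}
The case $k=1$ follows from \eqref{ansatz}. For $k\ge2$ we have $\gamma_0^{(k)}=0$ and $\gamma_{l+1}^{(k)}=Df(\gamma_l)\gamma_l^{(k)}+P_l$. Each term of $P_l$ contains at least two lower derivatives of $\gamma_l$, of total order $k$. By induction on $k$,
\[
 |P_l|\le Ce^{-(k\lambda-(5k-8)\eta)(j-l)}.
\]
Summing $Df^{i-l-1}P_l$ over $l<i$ gives \eqref{ders}, since $(k-1)\lambda>(5k-4)\eta$.

In particular $|\gamma_i''|/|\gamma_i'|\le C$. By \eqref{good}, \eqref{ansatz} holds at $\xi=0$ with $K$ in place of $K+1$. For small $\rho$, a continuity argument therefore extends it to all of $I$. Moreover, the direction and the logarithmic length of $\gamma_j'$ vary by at most $C\rho$.

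By \eqref{beta}, $b_j=\sum_{i<j}\beta(Df(\gamma_i),\gamma_i')$, and $\beta$ is homogeneous of degree $-2$ in its second argument. For $1\le k\le3$, both $|\gamma_i^{(k+1)}|/|\gamma_i'|$ and $|(Df\circ\gamma_i)^{(k)}|$ are at most $Ce^{-k(\lambda-7\eta)(j-i)}$. So the third derivative of the $i$th term is at most
\[
 Ce^{2(\lambda+\eta)(j-i)}e^{-3(\lambda-7\eta)(j-i)}=Ce^{-(\lambda-23\eta)(j-i)},
\]
which is summable. By \eqref{match}, passing to the parameter interval $[0,1]$ changes all these bounds by fixed factors. Negative times are treated with $f^{-1}$.

\section{Areas of Tubes}\label{tubes}

Here we prove Lemma~\ref{tube}, using most contracted directions as in \cite{BC}. Let $A_j=Df^j(z)$ and $A_{i,j}=Df^{j-i}(z_i)$, and regard $\mathbf e_j$ as a unit vector. We have
\[
 \|A_j\|\,|\mathbf e_j\wedge\mathbf e_{j+1}|\le|A_j\mathbf e_{j+1}|\le C/\|A_j\| .
\]
Summing and using \eqref{reg} gives $|\mathbf e_j\wedge\mathbf e_a|\le Ce^{-2(\lambda-\eta)j}$, which proves (a). It follows that, for $j\le a$,
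\begin{equation}\label{contr}
 |A_j\mathbf e_a|\le Ce^{-(\lambda-3\eta)j},\qquad|A_jw|\ge c\|A_j\|\,|w|,
\end{equation}
for every $w$ at an angle at least $c_0$ to $\mathbf e_a$. Lemma~\ref{tri}, applied to such a $w$, now gives
\[
 \|A_{i,j}\|\,\|A_i\|\le Ce^{4\eta i}\|A_j\|,\qquad i\le j\le a .
\]

Let $\tilde A_j=M_{j-1}\cdots M_0$, where $\|M_i-Df(z_i)\|\le C\rho e^{-\lambda i/2}$. Then
\[
 \tilde A_j-A_j=\sum_{i<j}A_{i+1,j}(M_i-Df(z_i))\tilde A_i .
\]
Since $4\eta<\lambda/2$, induction on $j$ shows that $\|\tilde A_j-A_j\|\le C\rho\|A_j\|$ for small $\rho$. Taking $M_i=Df(f^iz')$ proves (b).

For $z',z''\in U(z,2\rho)$, take $M_i$ to be the average of $Df$ over the segment joining $f^iz'$ to $f^iz''$. Then $f^jz'-f^jz''=\tilde A_j(z'-z'')$. Under the angle condition, \eqref{contr} gives $c\|A_j\|\,|z'-z''|\le4\rho e^{-\lambda j/2}$ for every $j\le a$. This proves (c).

By (b), the points of $U(z,\rho)$ satisfy \eqref{reg} with $K_2+1$, and hence \eqref{contr} with a uniform constant. On this set $\mathbf e_a$ is a continuous line field close to $\mathbf e_a(z)$, because $a$ is large and $\rho$ is small. Follow an integral curve of this field from $z$ for a length $c\rho$. By \eqref{contr} and $\lambda-3\eta>\lambda/2$, the curve cannot leave $U(z,\rho/2)$ if $c$ is small.

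From each point of the curve, move perpendicularly to $\mathbf e_a(z)$ by at most $\rho\,r(z)/8$. By (b), this moves the $j$th image by at most $\rho e^{-\lambda j/2}/4$, so we remain in $U(z,\rho)$. The region swept out has area at least $c\rho^2r(z)$, which proves (d).

\end{document}
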